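\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\snorm}[1]{\lVert#1\rVert}
\newcommand{\sang}[1]{\langle#1\rangle}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\on}{\operatorname}
\newcommand{\tr}{\on{tr}}
\newcommand{\dist}{\on{dist}}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}

\title{On the smoothed analysis of matrix polynomials with discrete noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

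\begin{document}
\begin{abstract}
Let $P$ be a real polynomial in noncommuting variables which is irreducible over $\mb C$, and let $X_i=(A_i+M_i)/\sqrt n$. Here the $M_i$ are independent $n\times n$ matrices with i.i.d sub-Gaussian entries of mean $0$ and variance $1$, and the $A_i$ are arbitrary matrices, all but $o(n)$ of whose singular values are $O(\sqrt n)$. We prove two results on the smallest singular value of $P(X)$.
\begin{enumerate}
\item For all $\epsilon\ge0$, we have $\mb P[s_n(P(X))\le\epsilon/n]=O(\epsilon)+2e^{-\Omega(n)}$.
\item For all $\epsilon\ge e^{-o(n)}$,
\[\mb P[s_n(P(X))\le\epsilon/n]=1-e^{-\kappa\epsilon-\kappa^2\epsilon^2/2}+o(\epsilon),\]
where $2\kappa/\pi$ is the density at the origin of the limiting singular value distribution.
\end{enumerate}
Thus the invertibility theorem of Rudelson and Vershynin and the universality theorem of Tao and Vu hold for every irreducible polynomial, in the setting of smoothed analysis. For instance, the smallest singular value of the commutator of two random sign matrices obeys Edelman's law.
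\end{abstract}
\maketitle

\section{Introduction}
For a real $n\times n$ matrix $A$, let $s_1(A)\ge\dots\ge s_n(A)$ be its singular values. The smallest of these, $s_n(A)=\snorm{A^{-1}}^{-1}$, is the distance from $A$ to the set of singular matrices. It is usually the harder factor to estimate in the condition number $s_1(A)/s_n(A)$, which governs the propagation of errors in a linear system. In computations, the matrix to be inverted is often assembled from several inputs by sums and products. We study the smallest singular value of such an expression when the inputs are subject to random noise, which may be discrete.

\subsection{Smoothed analysis}
Smoothed analysis \cite{ST} asks for guarantees which hold after an arbitrary input has been randomly perturbed. Let $G$ be an $n\times n$ matrix of independent standard Gaussians. Sankar, Spielman, and Teng \cite{SST} proved that, for every $A$ and $\epsilon\ge0$,
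\begin{equation}\label{eq:SST}
\mb P[s_n(A+G)\le\epsilon/\sqrt n]\le C\epsilon.
\end{equation}
For $A=0$, Edelman \cite{Ede} found the limiting law:
\begin{equation}\label{eq:Edelman}
\mb P[s_n(G)\le\epsilon/\sqrt n]\to F(\epsilon):=1-e^{-\epsilon-\epsilon^2/2}.
\end{equation}
More generally, $(\sqrt n\,s_{n+1-k}(G))_{k\ge1}$ converges in finite-dimensional distributions to a sequence $(\beta_k)_{k\ge1}$, the real hard-edge (or Bessel) process \cite{RR}.

\subsection{Discrete noise}
Let $M$ have i.i.d sub-Gaussian entries with mean $0$ and variance $1$. Rudelson and Vershynin \cite{RV08} showed that
\begin{equation}\label{eq:RV}
\mb P[s_n(A+M)\le\epsilon/\sqrt n]\le C\epsilon+2e^{-cn}
\end{equation}
when $\snorm A=O(\sqrt n)$. Jain, Sah, and Sawhney \cite{JSS} showed that it is enough for a positive proportion of the singular values of $A$ to be $O(\sqrt n)$. Some assumption on $A$ is necessary, by examples of Rudelson (see \cite{JSS}) and of Tao and Vu \cite{TVs}.

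For $A=0$, Tao and Vu \cite{TV} proved that the limit \eqref{eq:Edelman} is universal. Sah, Sahasrabudhe, and Sawhney \cite{SSS} carried this down to exponentially small $\epsilon$, and the exact Spielman--Teng conjecture for sign matrices is treated in the recent preprints \cite{HC,Gong}. For finer results on certain deformed ensembles, see \cite{CL,CES}.

\subsection{Polynomials in random matrices}
Much less is known for a polynomial in several random matrices, whose entries are strongly dependent. Cook, Guionnet, and Husson \cite{CGH} proved an inverse-polynomial lower bound on $s_n$ for quadratic polynomials in Ginibre matrices. Recent works of Han \cite{Han1,Han2} and of Collins, Kitagawa, Miyagawa, Yuan, and Zhong \cite{CKMYZ} give lower bounds in arbitrary degree, with non-Gaussian entries allowed in \cite{Han2}. These estimates are aimed at convergence to the Brown measure, which requires neither the order of $s_n$ nor its law. Bulk eigenvalue statistics of polynomials in Wigner matrices are the subject of \cite{Bulk}.

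There is an algebraic obstruction to extending \eqref{eq:Edelman} and \eqref{eq:RV} to all polynomials.

\begin{example}\label{ex:product}
Let $X_1,X_2$ be independent copies of $G/\sqrt n$, so that $s_n(X_i)$ has order $1/n$. If $u$ is the top left-singular vector of $X_1^{-1}$, then $\snorm{X_2^{-1}u}_2$ has order $\sqrt n$. Hence $s_n(X_1X_2)$ has order at most $n^{-3/2}$.
\end{example}

\subsection{Our results}
We show that factorization is the only obstruction.

\begin{definition}
A real polynomial $P$ in noncommuting variables $x_1,\dots,x_g$ is \emph{irreducible} if it is nonconstant and is not a product of two nonconstant polynomials with complex coefficients. As in \cite{JSS}, the \emph{$K$-rank} of an $n\times n$ matrix is the number of its singular values which are at least $K\sqrt n$.
\end{definition}

Throughout, $\xi$ is a sub-Gaussian random variable with mean $0$ and variance $1$, the $n\times n$ matrices $M_1,\dots,M_g$ have independent copies of $\xi$ as entries, $A_1,\dots,A_g$ are deterministic real matrices, and
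\[X=(X_1,\dots,X_g),\qquad X_i=(A_i+M_i)/\sqrt n.\]

\begin{theorem}\label{thm:tail}
Let $P$ be irreducible and let $K>0$. There are $C,c,\eta>0$, depending only on $P$, $K$, and $\xi$, such that if each $A_i$ has $K$-rank at most $\eta n$, then for all $\epsilon\ge0$,
\[\mb P[s_n(P(X))\le\epsilon/n]\le C\epsilon+2e^{-cn}.\]
\end{theorem}

Our main result evaluates this probability.

\begin{theorem}\label{thm:law}
Let $P$ be irreducible, let $K>0$, and suppose that each $A_i$ has $K$-rank $o(n)$. Suppose that the expected empirical distribution of the singular values of $P(X)$ converges weakly to $\nu$. Then
\[\kappa=\frac\pi2\lim_{x\downarrow0}\frac{\nu([0,x])}x\]
exists and is finite. For every $\delta>0$ there is $c>0$ such that, for all large $n$ and all $\epsilon\ge0$,
\begin{equation}\label{eq:main}
\big|\mb P[s_n(P(X))\le\epsilon/n]-F(\kappa\epsilon)\big|\le\delta\epsilon+e^{-cn}.
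\end{equation}
If $\kappa>0$, then also $(\kappa n\,s_{n+1-k}(P(X)))_{k\ge1}\to(\beta_k)_{k\ge1}$ in finite-dimensional distributions.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item The convergence hypothesis always holds along a subsequence. The $A_i$ need not be normal or in general position, and their large singular values may be of any size.
\item Irreducibility cannot be dropped, by Example~\ref{ex:product}. It is a mild condition: by a theorem of Vol\v ci\v c \cite{Vol}, $P-z$ is irreducible for all but finitely many $z$, unless $P=p(Q)$ for a univariate $p$ of degree at least $2$.
\item The constant $\kappa$ is given by a finite-dimensional fixed point equation; see \eqref{eq:kappaP}. For $P=x_1$, let $\mu$ be the limiting singular value distribution of $A_1/\sqrt n$. Then $\kappa$ is the positive root of $\int(\kappa^2+x^2)^{-1}d\mu(x)=1$, and is $0$ if there is no such root.
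\item The exponent $c$ in \eqref{eq:main} depends on $\delta$. For $P=x_1$ and $A_1=0$, the result of \cite{SSS} has no such dependence. We do not treat polynomials involving transposes.
\end{enumerate}
\end{remark}

\begin{corollary}\label{cor:commutator}
For every sequence $\epsilon=\epsilon_n\ge e^{-o(n)}$,
\[\mb P[s_n(M_1M_2-M_2M_1)\le\epsilon]=(1+o(1))\big(1-e^{-\epsilon-\epsilon^2/2}\big).\]
\end{corollary}

\subsection{Notation}
We write $\sigma_k(\cdot)$ for the $k$th \emph{smallest} singular value, $\snorm\cdot$ for the operator norm, and $\snorm\cdot_2$ for the Euclidean or Hilbert--Schmidt norm. A \emph{frame} is a matrix with orthonormal columns. The letter $G$ denotes a square standard Gaussian matrix, independent of everything else. Constants $C,c>0$ may change from line to line, and $n$ is assumed to be large.

\section{Proof of \texorpdfstring{Theorem~\ref{thm:tail}}{Theorem 1.3}}
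We first replace $P(X)$ by a block matrix which is linear in the $X_i$. Its block rows are independent, so the geometric method of \cite{RV08} becomes available. The difficulty is that a $d\times d$ block contains only $g$ random variables. The main point (Lemma~\ref{lem:nondeg}) is that irreducibility removes this degeneracy on vectors close to the kernel.

The following notion is King's stability \cite{King} for the Kronecker quiver.

\begin{definition}[Stable pencils]
A \emph{pencil} is an expression $L=C_0+\sum_{i=1}^gC_ix_i$ with $C_i\in\mb R^{d\times d}$. For a subspace $\mc V$ of $\mb C^d$ or of $\mb C^{d\times d}$, put $L\mc V=C_0\mc V+\dots+C_g\mc V$. We call $L$ \emph{stable} if it is nonconstant and $\dim L\mc V>\dim\mc V$ for every subspace $0\ne\mc V\subsetneq\mb C^d$.
\end{definition}

If $L$ is stable, then $L\mb C^d=\mb C^d$, and passing to annihilators shows that $L^T$ is stable. Moreover, $C_1,\dots,C_g$ have no common kernel, and neither do their transposes. The next lemma belongs to Cohn's factorization theory (cf.\ \cite{Cohn,HKV}); we prove the form that we need.

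\begin{lemma}[Linearization]\label{lem:linear}
If $P$ is irreducible, there is a stable pencil $L$ such that $P(X)$ is invertible exactly when $L(X)=C_0\otimes\on{Id}+\sum_iC_i\otimes X_i$ is, and then
\[P(X)^{-1}=(e_1^T\otimes\on{Id})L(X)^{-1}(e_1\otimes\on{Id}).\]
\end{lemma}
\begin{proof}
We use two classical facts about $\mc R=\mb C\langle x_1,\dots,x_g\rangle$: it embeds in a skew field, and its right ideals are free modules \cite{Cohn}. By Higman's trick \cite{Hig}, there is a real pencil
\[L=\begin{pmatrix}a&r\\q&Q\end{pmatrix},\qquad Q\text{ invertible over }\mc R,\qquad P=a-rQ^{-1}q,\]
with one unitriangular block in $Q$ for each nonlinear monomial. Take such a pencil of minimal size $d$. The formula for the inverse is the Schur complement formula, so only stability needs proof. We may assume $d\ge2$.

\textbf{Step 1: }Call $y\ne0$ a \emph{constant column} of a pencil if $C_iy=0$ for all $i\ge1$, and define constant rows similarly. A pencil which is invertible over $\mc R$ has both: take a nonzero column, or row, of the coefficient of a longest word in its inverse.

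We claim that $L$ has neither. Suppose that $y=(y_1,y')$ is a constant column, which we may take to be real. If $y_1=0$, then $Qy'$ is a nonzero constant vector. After subtracting a constant combination of the lower rows from the first, we have $ry'=0$. After changes of basis in the last $d-1$ rows and columns, the last column of $L$ is $e_d$. These operations preserve the Schur complement, and so does deleting the last row and column. This contradicts minimality. In the same way, no constant row has first coordinate $0$.

If $y_1\ne0$, we add constant multiples of the other columns to the first so as to make it constant. A constant row $\phi$ of $Q$ then gives a constant row $(0,\phi)$ of $L$, which we have excluded. The claim follows by symmetry.

\textbf{Step 2: }If $L$ is not stable, then complex changes of basis make it block upper triangular, with nonempty square diagonal blocks. By Step 1, neither block is invertible over $\mc R$. Hence $L=EE'$ with $E,E'\in\mc R^{d\times d}$ both non-invertible. Since $P\ne0$, both are invertible over the skew field, so they are injective.

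The module $\mc R^d/E\mc R^d$ is a quotient of $\mc R^d/L\mc R^d\cong\mc R/P\mc R$. It is therefore $\mc R/\mc J$ for a right ideal $\mc J\ni P$. By Schanuel's lemma, the free module $\mc J$ has rank one. Thus $\mc J=P'\mc R$ and $P=P'P''$. If $P'$ is constant, then $E$ is onto. If $P''$ is constant, then $L\mc R^d=E\mc R^d$, so $E'$ is onto. Either case is a contradiction.
\end{proof}

From now on, $L$ is any stable pencil, and
\[H=L(X)=B+Y,\qquad Y=n^{-1/2}\sum_{i=1}^gC_i\otimes M_i.\]
We view $H$ as an $n\times n$ array of $d\times d$ blocks. A matrix $w$ with $dn$ rows has blocks $w(1),\dots,w(n)$, each with $d$ rows. For $I\subseteq[n]$, we write $H_I,B_I,Y_I$ for the block rows indexed by $I$, and $H^I$ for the matrix $H$ with these rows replaced by zero. Thus
\[\sqrt n\,Y_jw=\sum_{i=1}^g\sum_{k=1}^n(M_i)_{jk}C_iw(k).\]
Splitting off the large singular values of the $A_i$ gives $H=H_\circ+B_\ast$. Here $B_\ast$ is deterministic of rank at most $dg\eta n$, and $\snorm{H_\circ},\snorm Y\le C$ with probability at least $1-e^{-n}$.

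\begin{lemma}[Expansion]\label{lem:expansion}
Let $\mc U=\{\omega\in\mb R^{d\times d}:\tr(C_i\omega)=0\text{ for }1\le i\le g\}$. Every nonzero subspace $\mc V\subseteq\mc U$ satisfies $\dim L\mc V>\dim\mc V$.
\end{lemma}
\begin{proof}
We work over $\mb C$. The maps $\pi_\zeta(\omega)=\omega\zeta$, for $\zeta\in\mb C^d$, commute with the $C_i$. Hence
\[\dim L\mc V\ge\dim L(\pi_\zeta\mc V)+\dim L(\mc V\cap\ker\pi_\zeta).\]
By induction, $\dim L\mc V\ge\dim\mc V$ for all $\mc V$. If equality holds for $\mc V$, then it holds for $\pi_\zeta\mc V$ and $\mc V\cap\ker\pi_\zeta$. So on a minimal counterexample $\mc V$, each $\pi_\zeta$ is either zero or an isomorphism onto $\mb C^d$. Any two isomorphisms have a nontrivial singular linear combination, so the $\pi_\zeta|_{\mc V}$ are all proportional. Thus $\mc V=\{yy_0^T:y\in\mb C^d\}$ for some $y_0\ne0$. The definition of $\mc U$ now gives $y_0^TC_i=0$ for all $i\ge1$, a contradiction.
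\end{proof}

We will use Esseen's inequality: if a random vector $\zeta\in\mb R^q$ has characteristic function $\varphi$, then $\sup_y\mb P[\snorm{\zeta-y}_2\le r]\le C_qr^q\int_{\snorm\theta_2\le1/r}|\varphi(\theta)|\,d\theta$.

\begin{lemma}[Small ball estimate]\label{lem:smallball}
Let $f_1,f_2,\dots$ be finitely many vectors in $\mb R^q$, and suppose that those of norm at most $\Lambda/\sqrt n$ satisfy $\sum f_kf_k^T\succeq\lambda\on{Id}$. For independent copies $\xi_k$ of $\xi$ and all $r\ge n^{-1/2}$,
\[\sup_y\mb P\Big[\Big\lVert\sum_k\xi_kf_k-y\Big\rVert_2\le r\Big]\le C(q,\lambda,\Lambda,\xi)\,r^q.\]
\end{lemma}
\begin{proof}
The short vectors alone give $|\varphi(\theta)|\le e^{-\lambda\snorm\theta_2^2/4}$ for $\snorm\theta_2\le c\sqrt n$. Apply Esseen's inequality with radius $r/c$.
\end{proof}

\begin{lemma}[Non-degeneracy near the kernel]\label{lem:nondeg}
There are $\eta,\delta_0,c_0,c>0$ such that, for $|I|\le\eta n$, the following event $\Omega_I$ has probability at least $1-e^{-cn}$. For every $dn\times d$ matrix $w$ with $\snorm{H^Iw}_2\le\delta_0\snorm w_2$, and every $J\subseteq[n]$ with $|J|\le\delta_0n$,
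\[\sum_{k\notin J}\sum_{i=1}^g\big(\tr C_iw(k)\big)^2\ge c_0\snorm w_2^2.\]
\end{lemma}
\begin{proof}
Let $\mc S$ be the span of all matrices $B_\ast w$ and all $w$ supported on $I$, so that $\dim\mc S=O(\eta n)$. For a subspace $\mc V\subseteq\mc U$, call $w$ \emph{$(\mc V,\delta)$-bad} if, for some $J$ with $|J|\le\delta n$,
\[\snorm w_2=1,\qquad\dist(H_\circ w,\mc S)\le\delta,\qquad\sum_{k\notin J}\dist(w(k),\mc V)^2\le\delta^2.\]
We prove the following by induction on $r$. There is $\delta_r>0$ such that, if $\eta\le\delta_r$, then with probability $1-e^{-\Omega(n)}$ no $w$ is $(\mc V,\delta_r)$-bad for any $r$-dimensional $\mc V\subseteq\mc U$. The case $\mc V=\mc U$ implies the lemma.

If $\mc V'$ is close enough to $\mc V$, then $(\mc V',\delta/2)$-bad implies $(\mc V,\delta)$-bad. By compactness of the Grassmannian, it suffices to treat one fixed $\mc V$ and some $\delta=\delta(\mc V)$. Constants below may depend on $\mc V$ and $\delta_{r-1}$, but not on $\delta$.

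\textbf{Step 1: }Suppose that $\snorm{H_\circ}\le C$ and that $w$ is bad. Let $w'(k)$ be the projection of $w(k)$ onto $\mc V$ for $k\notin J$, and let $w'=0$ on $J$. Round the restriction of $w$ to $J$ to a point $w''$ of a $\delta$-net. Round the point of $\mc S$ nearest to $H_\circ w$ to a point $y$ of a $\delta$-net. Then
\begin{equation}\label{eq:rounded}
\snorm{H_\circ(w'+w'')-y}_2\le C\delta.
\end{equation}
For $\eta\le\delta$, there are $\exp(O(\delta\log(1/\delta)n))$ possible triples $(J,w'',y)$. We fix one.

\textbf{Step 2: }If $r=0$, then $w'=0$ and $\snorm{w''}_2\ge1/2$. As the $C_i$ have no common kernel, the independent sub-Gaussian vectors $\sqrt nY_jw''$ have second moment at least $c$. By the Paley--Zygmund inequality, each lies in any given ball of radius $c$ with probability at most $1-c$. By tensorization \cite[Lemma~2.2]{RV08}, \eqref{eq:rounded} has probability at most $e^{-cn}$. This survives the union bound for small $\delta$.

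\textbf{Step 3: }Let $r\ge1$ and $\delta\le\delta_{r-1}/2$. We may assume the conclusion for $r-1$. The set $J'=\{k:\snorm{w'(k)}_2^2>2/(\delta_{r-1}n)\}$ has size at most $\delta_{r-1}n/2$. For a unit vector $\theta\in\mc V$, the matrix $w$ is not $(\mc V\cap\theta^\perp,\delta_{r-1})$-bad, so
\begin{equation}\label{eq:wspread}
\sum_{k\notin J'}\sang{\theta,w'(k)}^2\ge\delta_{r-1}^2/2.
\end{equation}
Among the $\mc V$-valued $w'$ of norm at most $1$ which vanish on $J$ and satisfy \eqref{eq:wspread}, choose a maximal $\delta$-separated set $\mc N$. We may take $w'\in\mc N$ in \eqref{eq:rounded}. Condition on the columns of the $M_i$ indexed by $J$. This fixes $H_\circ w''$.

Let $\mc W=\sum_{i\ge1}C_i\mc V$ and $q=\dim\mc W\ge1$. Modulo $\mc W$, the $j$th block of $H_\circ w'$ equals $C_0w'(j)$, which is not random. By Lemma~\ref{lem:expansion}, the map $\mc V\to\mb R^{d\times d}/\mc W$ induced by $C_0$ has rank at least $r+1-q$. Its kernel therefore has dimension at most $q-1$. By comparing volumes, at most $C^n\delta^{-(q-1)n}$ points of $\mc N$ satisfy \eqref{eq:rounded} modulo $\mc W$.

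Fix such a point. By \eqref{eq:wspread}, Lemma~\ref{lem:smallball} applies to each $\sqrt nY_jw'$ in the space $\mc W$. Under \eqref{eq:rounded}, all but $n/(2q)$ of these vectors lie in prescribed balls of radius $C\delta$. This has probability at most $C^n\delta^{(q-1/2)n}$. The union bound gives $(C\delta^{1/2})^n$, which completes the induction.
\end{proof}

We record two consequences. Taking $w=v\zeta^T$, we see that on $\Omega_I$, every unit vector $v$ with $\snorm{H^Iv}_2\le\delta_0$ satisfies
\begin{equation}\label{eq:single}
\sum_{k\notin J}\sum_{i=1}^gC_iv(k)v(k)^TC_i^T\succeq c_0\on{Id}\qquad\text{whenever }|J|\le\delta_0n.
\end{equation}
Next, for a $dn\times q$ frame $W$, call the index $k$ \emph{light} if $\snorm{W(k)}_2^2\le q/(\delta_0n)$. All but $\delta_0n$ indices are light. Call $W$ \emph{spread} if
\[\sum_{k\text{ light}}\sum_{i=1}^g\sang{\Theta,C_iW(k)}^2\ge c_0\snorm\Theta_2^2\qquad\text{for all }\Theta\in\mb R^{d\times q}.\]
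Taking $w=W\Theta^T$, we see that on $\Omega_I$, every frame with $\snorm{H^IW}\le\delta_0$ is spread.

Let $\varphi_W$ be the characteristic function of $\sqrt nY_jW$. We now exclude arithmetic structure by means of a least common denominator \cite{RV08,RV09}. Since $B_\ast$ is unbounded, we follow \cite{JSS} in adapting the nets to the shift.

\begin{lemma}[Kernel frames are unstructured]\label{lem:LCD}
For each $s\ge1$ there is $c_s>0$ such that, for $|I|=s$, the following holds with probability at least $1-e^{-c_sn}$. Every frame $W$ with at least $d$ columns and $H^IW=0$ is spread, and
\[|\varphi_W(\Theta)|\le e^{-c\snorm\Theta_2^2}+e^{-cn}\qquad\text{for }\snorm\Theta_2\le e^{c_sn}.\]
\end{lemma}
\begin{proof}
We can write $\Theta=\Theta'O^T$, where $O$ is a frame with $d$ columns, and then $\varphi_W(\Theta)=\varphi_{WO}(\Theta')$. So it suffices to consider spread frames with $d$ columns.

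\textbf{Step 1: }Put $a_W(\Theta)=(\sang{\Theta,C_iW(k)})_{i,k}\in\mb R^{gn}$. Choose $\lambda>0$ so that its light coordinates have size at most $1/2$ when $\snorm\Theta_2\le\lambda\sqrt n$. For a small $\mu\in(0,\lambda)$, on which the constants below do not depend, let
\[D(W)=\inf\{\snorm\Theta_2:\snorm\Theta_2\ge\lambda\sqrt n,\ \dist(a_W(\Theta),\mb Z^{gn})\le\mu\sqrt n\}.\]
Then $\dist(a_W(\Theta),\mb Z^{gn})\ge\min(c\snorm\Theta_2,\mu\sqrt n)$ whenever $\snorm\Theta_2<D(W)$. Let $\bar\xi$ be the difference of two independent copies of $\xi$. We have $|\mb Ee^{\mathrm iu\xi}|\le\exp(-c\,\mb E\dist(u\bar\xi/2\pi,\mb Z)^2)$ and $\mb P[1\le|\bar\xi|\le C]\ge c$. Therefore
\begin{equation}\label{eq:char}
|\varphi_W(\Theta)|\le e^{-c\snorm\Theta_2^2}+e^{-c\mu^2n}\qquad\text{for }\snorm\Theta_2\le cD(W).
\end{equation}
It remains to exclude $D\le D(W)<2D$ for dyadic $D\in[\lambda\sqrt n,e^{2c_sn}]$.

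Put $\rho=\mu\sqrt n/D$. If $c_s$ is small in terms of $\mu$, then \eqref{eq:char} and Esseen's inequality show that $\sqrt nY_jW$ lies in a given ball of radius $r\ge\rho$ with probability at most $Cr^{d^2}$. Hence $\mb E\exp(-n\snorm{H_jW}_2^2/\rho^2)\le C\rho^{d^2}$. By Markov's inequality, for each such $W$,
\begin{equation}\label{eq:oneframe}
\mb P[\snorm{H^IW}_2\le C\rho]\le C^n\rho^{d^2(n-s)}.
\end{equation}

\textbf{Step 2: }Let $\snorm w_\ast=\max(\snorm w_2,\snorm{B_\ast^Iw}_2)$, and let $\mc K$ be its unit ball. If $\snorm{H_\circ}\le C$, then $\snorm{H^Iw}_2\le C\snorm w_\ast$ for all $w$, and kernel frames lie in $C\mc K$. Among the spread frames in $C\mc K$ with $D\le D(W)<2D$, let $\mc N$ be a maximal set which is $\rho$-separated in $\snorm\cdot_\ast$. We claim that
\begin{equation}\label{eq:net}
|\mc N|\le D^{d^2}C^n\mu^{n/2}\rho^{-d^2n}.
\end{equation}
Given this, \eqref{eq:oneframe} bounds the probability of a kernel frame at level $D$ by $D^{d^2}C^n\mu^{n/2}\rho^{-d^2s}$. This is at most $e^{-n}$ if we choose first $\mu$ and then $c_s$ small enough.

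\textbf{Step 3: }Each $W\in\mc N$ admits an integer matrix $\Theta$ with $D/2\le\snorm\Theta_2\le3D$ and $\dist(a_W(\Theta),\mb Z^{gn})\le2\mu\sqrt n$. There are $O(D^{d^2})$ choices, so we fix one. Choose $i\ge1$ such that $\omega=C_i^T\Theta$ has norm of order $D$. The disjoint $\snorm\cdot_\ast$-balls of radius $\rho/2$ around the corresponding points of $\mc N$ lie in
\[\mc X=\{w\in C\mc K:\dist(\Pi w,\mb Z^n)\le C\mu\sqrt n\},\qquad\Pi w=(\sang{\omega,w(k)})_k.\]
Let $E$ be the space of all $w$ with $w(k)\in\mb R\omega$ for every $k$ and $B_\ast^Iw=0$. Its dimension $q$ is at least $n/2$ if $\eta$ is small. Let $\mb B_E$ be its unit ball.

On $E$, the map $\Pi$ is $\snorm\omega_2$ times an isometry. So $\Pi$ sends each slice of $C\mc K$ parallel to $E$ into a $q$-dimensional disc of radius $CD$. The $2\sqrt n$-neighborhood of this disc has volume at most $C^n(D/\sqrt n)^q$. This bounds the number of integer points within $\sqrt n$ of the disc. Each such point accounts for a ball of radius $C\mu\sqrt n/D$ in the slice. Hence each slice of $\mc X$ has volume at most $C^n\mu^q\on{vol}(\mb B_E)$.

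Finally, the projection of $\mc K$ onto $E^\perp$ is $\mc K\cap E^\perp$, and $(\mc K\cap E^\perp)+\mb B_E\subseteq2\mc K$. Thus $\on{vol}\mc X\le C^n\mu^{n/2}\on{vol}\mc K$, which gives \eqref{eq:net}.
\end{proof}

Following Tao and Vu \cite{TV}, we now pass to a small matrix. For $|I|=s$, choose a $dn\times ds$ frame $W_I$ in the kernel of $H^I$, depending only on $H^I$, and set
\[R_I=\sqrt n\,H_IW_I.\]
Let $t_k=n\sigma_k(H)$, with corresponding left-singular vectors $u_k$. If $H$ is invertible, then the block columns of $H^{-1}$ indexed by $I$ form the matrix $\sqrt nW_IR_I^{-1}$. Let $\zeta_j$ be the $dn\times d$ matrix whose $k$th row is $\sqrt n\,u_k(j)^T/t_k$. It follows that
\begin{equation}\label{eq:sample}
\text{the numbers }\frac1{s\,\sigma_k(R_I)^2}\text{ are the nonzero eigenvalues of }\Gamma_I=\frac1s\sum_{j\in I}\zeta_j\zeta_j^T.
\end{equation}
For a uniformly random $I$, we have $\mb E_I\Gamma_I=\on{diag}(t_k^{-2})$.

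\begin{lemma}[Local limit theorem]\label{lem:LLT}
Let $\alpha=\sqrt{c_0}$. Fix $s$, and let $I$ be a uniformly random $s$-subset of $[n]$. There are $c_s>0$ and random $ds\times ds$ matrices $Z$ such that $R'=R_I+e^{-c_sn}G$ has the following properties.
\begin{enumerate}
\item The total variation distance between the laws of $R'$ and $Z+\alpha G$ is $o(1)$.
\item Uniformly in $\epsilon\ge0$,
\[\mb P[\sigma_1(R')\le\epsilon]=\mb P[\sigma_1(Z+\alpha G)\le\epsilon]+o(1)\epsilon+O(e^{-c_sn}).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on $I$ and on $H^I$, and assume the conclusion of Lemma~\ref{lem:LCD}. (Otherwise, put $Z=0$.) Constants may depend on $s$. Let $f$ be the density of $\sqrt nY_IW_I+e^{-c_sn}G$. If $c_s$ is much smaller than the constant in Lemma~\ref{lem:LCD}, then $\int(1+\snorm\Theta_2)|\widehat f(\Theta)|\,d\Theta\le C$. Thus $f$ is bounded and $C$-Lipschitz.

The part of $\sqrt nY_IW_I$ coming from light indices has coefficients $O(n^{-1/2})$, and its covariance lies between $c_0\on{Id}$ and $C\on{Id}$. Replace this part by a Gaussian with the same covariance. The resulting matrix has the form $Z'+\alpha G$, so its density $f'$ is also bounded and $C$-Lipschitz. By Lindeberg's theorem, the two laws are at L\'evy--Prokhorov distance $o(1)$. Hence $\snorm{f-f'}_\infty=o(1)$.

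Both laws are uniformly sub-Gaussian, so the Lipschitz bounds give $f(x),f'(x)\le Ce^{-c\snorm x_2^2}$. Therefore
\[|f(x)-f'(x)|\le o(1)e^{-c\snorm x_2^2/2}.\]
Put $Z=Z'+\sqrt nB_IW_I$. Integrating the last bound gives (1). Integrating it over the set where $\sigma_1(x+\sqrt nB_IW_I)\le\epsilon$, and using \eqref{eq:SST}, gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Let $h=(\sum_kt_k^{-2})^{1/2}$, which is infinite if $H$ is singular. We claim that for every stable pencil and all $\epsilon\le1$,
\begin{equation}\label{eq:HS}
\mb P[h\ge1/\epsilon]\le\frac Cn\sum_{j=1}^n\mb P[\sigma_1(R_j)\le C\epsilon]+e^{-cn}\le C'\epsilon+e^{-c'n}.
\end{equation}
The theorem then follows from Lemma~\ref{lem:linear}. The second inequality follows from Lemma~\ref{lem:LLT} with $s=1$ and from \eqref{eq:SST}.

For the first, we may assume that $\Omega_\emptyset$ holds for $H^T$. By \eqref{eq:single}, we then have $\sum_{j\notin J}\snorm{u_k(j)}_2^2\ge c$ whenever $\sigma_k(H)\le\delta_0$ and $|J|\le\delta_0n$. The remaining values of $k$ contribute $O(1/n)$ to $h^2$. So if $1/\epsilon\le h<\infty$, then $n^{-1}\sum_{j\notin J}\snorm{\zeta_j}_2^2\ge ch^2$ for all such $J$. It follows that at least $\delta_0n$ indices satisfy $\snorm{\zeta_j}_2\ge ch$. By \eqref{eq:sample}, these indices satisfy $\sigma_1(R_j)\le C\epsilon$. If $H$ is singular, then $u_1(j)^TR_j=0$ for all $j$, and $u_1(j)\ne0$ for at least $\delta_0n$ indices. Markov's inequality now proves \eqref{eq:HS}.
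\end{proof}

\section{Proof of \texorpdfstring{Theorem~\ref{thm:law}}{Theorem 1.4}}
In \cite{TV}, the matrix $R_I$ is asymptotically Gaussian, and this identifies the limit. Here it contains a shift $Z$ about which we know nothing. We proceed in three stages. First, we show that the density of singular values near $0$ is the same at all scales between $1/n$ and $1$. Second, we show by convexity and a correlation inequality that, for \emph{any} $Z$, this density determines the law of the smallest singular values of $Z+G$. Third, in the spirit of \cite{SSS}, we use the local limit theorem to pass from fixed $\epsilon$ to small $\epsilon$.

If \eqref{eq:main} failed, it would fail along a subsequence with $c=o(1)$. We may therefore pass to subsequences freely. After the large singular values are removed, we may assume that the joint moments of the $A_i/\sqrt n$ and their transposes converge. The limits are the moments of elements $a_i$ of a von Neumann algebra $\mathfrak A$ with a faithful normal tracial state. Put $b=C_0\otimes1+\sum_iC_i\otimes a_i$, and let $\mathsf E$ denote the normalized trace in the second tensor factor, both for $\mathfrak A$ and for $n\times n$ matrices.

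For positive definite $S,T\in\mb R^{d\times d}$, define
\[\mc D(S,T)=\begin{pmatrix}T&b\\-b^*&S\end{pmatrix}^{-1},\qquad\bU(S,T)=\mathsf E(T+bS^{-1}b^*)^{-1},\qquad\bV(S,T)=\mathsf E(S+b^*T^{-1}b)^{-1}.\]
Thus $\bU$ and $\bV$ come from the diagonal blocks of $\mc D$. Define $\mc D_n,\bU_n,\bV_n$ in the same way, with $B$ in place of $b$. On compact sets of pairs $(S,T)$, the matrix $\mc D_n$ and its derivatives are bounded independently of $B$. Since $B_\ast$ has rank $o(n)$, we have $(\bU_n,\bV_n)\to(\bU,\bV)$ locally uniformly.

Let $\Phi(V)=\sum_{i\ge1}C_iVC_i^T$ and $\Phi^*(U)=\sum_{i\ge1}C_i^TUC_i$. For $z\ge0$, the matrix Dyson equation (cf.\ \cite{HRS,AEKN}) is
\begin{equation}\label{eq:Dyson}
S=z+\Phi^*(\bU(S,T)),\qquad T=z+\Phi(\bV(S,T)),\qquad S,T\succ0.
\end{equation}
At $z=0$, solutions may be rescaled by $(S,T,\bU,\bV)\mapsto(\lambda S,T/\lambda,\lambda\bU,\bV/\lambda)$.

\begin{lemma}[Uniqueness]\label{lem:unique}
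At $z=0$, equation \eqref{eq:Dyson} has at most one solution up to rescaling.
\end{lemma}
\begin{proof}
Given two solutions, rescale the second by the least $\lambda$ for which $S'\succeq S$ and $T'\preceq T$. Then $\bU'\succeq\bU$ and $\bV'\preceq\bV$. Let $N_1,N_2,N_3,N_4$ be the kernels of $S'-S$, $T-T'$, $\bU'-\bU$, and $\bV-\bV'$, respectively. By minimality, $N_1$ and $N_2$ are not both zero. Subtracting the two systems gives
\begin{equation}\label{eq:inclusions}
C_iN_1\subseteq N_3,\qquad C_i^TN_2\subseteq N_4\qquad(i\ge1).
\end{equation}

Let $\mc H=L^2(\mathfrak A)$ and $E=T+bS^{-1}b^*$, and define $E'\preceq E$ similarly. As the trace is faithful, $E'^{-1}-E^{-1}$ vanishes on $N_3\otimes\mc H$. So if $x\in N_3\otimes\mc H$, then $p=E^{-1}x$ satisfies $(E-E')p=0$. This means that $p\in N_2\otimes\mc H$ and that $q=S^{-1}b^*p$ lies in $N_1\otimes\mc H$. Note that $(p,q)=\mc D(x,0)$. Arguing symmetrically for $N_4$, we obtain
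\begin{equation}\label{eq:Dmaps}
\mc D\big((N_3\oplus N_4)\otimes\mc H\big)\subseteq(N_2\oplus N_1)\otimes\mc H.
\end{equation}
In particular, $\bU N_3\subseteq N_2$ and $\bV N_4\subseteq N_1$. Together with \eqref{eq:inclusions}, these give $TN_2=\Phi(\bV)N_2\subseteq N_3$ and $SN_1\subseteq N_4$. Hence $\dim N_2=\dim N_3$ and $\dim N_1=\dim N_4$.

The restriction of $\mc D$ in \eqref{eq:Dmaps} is therefore a square matrix over $\mathfrak A$ which is bounded below. Since $\mathfrak A$ is finite, it is onto. So $b$ maps $N_1\otimes\mc H$ into $N_3\otimes\mc H$, and $b^*$ maps $N_2\otimes\mc H$ into $N_4\otimes\mc H$. Thus \eqref{eq:inclusions} holds for $i=0$ as well, and
\[\dim N_1\le\dim LN_1\le\dim N_2\le\dim L^TN_2\le\dim N_1.\]
By stability, $N_1$ and $N_2$ are the whole space.
\end{proof}

Let $\kappa_L=\sqrt{\tr\bU\tr\bV}$ at this solution, and let $\kappa_L=0$ if there is none. For $z>0$, put
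\[U=\mathsf E\,z(z^2+HH^T)^{-1},\qquad V=\mathsf E\,z(z^2+H^TH)^{-1},\qquad m(z)=\tr U=\tr V=\frac1n\sum_k\frac z{\sigma_k(H)^2+z^2}.\]
Let $\Omega$ be the event that $\Omega_{\{j\}}$ holds for all $j$, both for $H$ and for $H^T$. It implies $\Omega_\emptyset$ and has probability at least $1-e^{-cn}$.

\begin{lemma}[Bound on a single block]\label{lem:block}
Fix $j$, a subspace $\mc S\subseteq\mb R^{dn}$ of dimension at most $d$, an integer $\ell\ge8d+20$, and $\sigma\in[\sqrt\ell/n,\delta_0]$. There is a random variable $Z_j$ with $\mb EZ_j^4\le C$ such that, on $\Omega\cap\{\sigma_\ell(H)\le\sigma\}$, every $u\in\mb R^{dn}$ satisfies
\[\snorm{u(j)}_2\le Z_j\sqrt{n/\ell}\,\big(\sigma\snorm u_2+\dist(H^Tu,\mc S)\big).\]
\end{lemma}
\begin{proof}
Condition on $H^j$. We may assume that $\Omega_{\{j\}}$ holds and $\sigma_\ell(H^j)\le\sigma$, and otherwise put $Z_j=0$. Let $q=2d+5$ and $p=\lfloor(\ell-2d)/q\rfloor\ge\ell/(2q)$. There is a frame $W$ with $pq$ columns, orthogonal to $\mc S$, such that $\snorm{H^jW}\le\sigma$ and $B_jW=0$. Split it into spread frames $W_1,\dots,W_p$ with $q$ columns each, and let
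\[\gamma_a=\min_{\theta\in\mb S^{d-1}}\snorm{\sqrt n\,W_a^TY_j^T\theta}_2.\]
Let $n^{-1/2}\le r\le1$. We have $\snorm{\sqrt nY_jW_a}\le1/r$ except with probability $O(r^5)$. Applying Lemma~\ref{lem:smallball} on an $r^2$-net of $\mb S^{d-1}$ gives $\mb P[\gamma_a\le r]\le Cr^5$. Hence $\mb E(\gamma_a^2+1/n)^{-2}\le C$. By convexity, $Z=(p^{-1}\sum_a\gamma_a^2+1/n)^{-1/2}$ satisfies $\mb EZ^4\le C$. Now
\[\Big(\frac1n\sum_a\gamma_a^2\Big)^{1/2}\snorm{u(j)}_2\le\snorm{W^TY_j^Tu(j)}_2=\snorm{W^T(H-H^j)^Tu}_2\le\dist(H^Tu,\mc S)+\sigma\snorm u_2.\]
Also $(\sqrt p/n)\snorm{u(j)}_2\le\sigma\snorm u_2$. Adding the two bounds gives the lemma with $Z_j=CZ$.
\end{proof}

With $S_z=z+\Phi^*(U)$ and $T_z=z+\Phi(V)$, define
\[\on{err}(z)=\snorm{U-\bU_n(S_z,T_z)}+\snorm{V-\bV_n(S_z,T_z)}.\]

\begin{lemma}[Approximate Dyson equation]\label{lem:approx}
Fix $0<\epsilon\le1\le\Lambda$, let $R=4\Lambda/\epsilon$, and let
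\[\mc E(z)=\Omega\cap\{m(z)\ge\epsilon,\ m(Rz)\le\Lambda\}.\]
With constants depending on $\epsilon$ and $\Lambda$, the following holds for $C/n\le z\le\delta_0/R$. On $\mc E(z)$ we have $c\preceq S_z,T_z\preceq C$, and
\[\mb E[1_{\mc E(z)}\on{err}(z)]\le C/\sqrt{nz}.\]
Moreover, $\mb E\on{err}(z)\to0$ for each fixed $z>0$.
\end{lemma}
\begin{proof}
\textbf{Step 1: }On $\mc E(z)$, the singular values above $Rz$ contribute at most $2m(Rz)/R\le\epsilon/2$ to $m(z)$. Those below $Rz$ therefore contribute at least $\epsilon/2$. Hence $\sigma_\ell(H)\le Rz$ for $\ell=\lceil\epsilon nz/2\rceil$, and \eqref{eq:single} gives $S_z,T_z\succeq c$. The upper bound follows from $m(z)\le Rm(Rz)\le R\Lambda$.

\textbf{Step 2: }Let
\[\mc G=\begin{pmatrix}z&H\\-H^T&z\end{pmatrix}^{-1},\qquad\mc F=\begin{pmatrix}-\Phi(V)&Y\\-Y^T&-\Phi^*(U)\end{pmatrix}\mc G.\]
We claim that for every deterministic $\mc K$ with $\snorm{\mc K}\le1$,
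\begin{equation}\label{eq:test}
\mb E\big[1_{\mc E(z)}|n^{-1}\tr\mc F\mc K|\big]\le C/\sqrt{nz}.
\end{equation}
By symmetry, it suffices to treat the first $n$ diagonal blocks. Let $x=(x_1,x_2)$ be the $j$th block column of $\mc K$, and let $\psi=(\psi_1,\psi_2)=\mc Gx$. The $j$th diagonal block of $\mc F\mc K$ is
\[\Delta_j=Y_j\psi_2-\Phi(V)\psi_1(j).\]
Since $H^T\psi_1=z\psi_2-x_2$, Lemma~\ref{lem:block}, with $\mc S$ the column span of $x_2$, gives
\begin{equation}\label{eq:psi}
\snorm{\psi_1(j)}_2\le CZ_j\sqrt z\,\snorm\psi_2\qquad\text{on }\mc E(z).
\end{equation}

Let $Q=z(z^2+(H^j)^TH^j)^{-1}$. Eliminating the other blocks of $\psi_1$ from $\mc G^{-1}\psi=x$ gives
\[\psi_2=Q\big(x_2+z^{-1}(H^j)^Tx_1\big)+QB_j^T\psi_1(j)+QY_j^T\psi_1(j).\]
The columns of the first two terms lie in a space of dimension at most $2d$ which is independent of $Y_j$. If $\Pi$ is the projection onto this space, then
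\[\snorm{\Delta_j}_2\le\snorm{Y_jQY_j^T-\Phi(V)}\snorm{\psi_1(j)}_2+\snorm{Y_j\Pi}\big(\snorm\psi_2+\snorm{QY_j^T}\snorm{\psi_1(j)}_2\big).\]
The matrix $Q$ has norm at most $1/z$, and it differs from $z(z^2+H^TH)^{-1}$ by a matrix of rank at most $d$. So $\snorm{\mathsf EQ-V}\le C/(nz)$, and $\mc E(z)$ implies $\snorm Q_2^2\le Cn/z$. Condition on any $H^j$ with this last property. The conditional mean of $Y_jQY_j^T$ is $\Phi(\mathsf EQ)$. By the Hanson--Wright inequality \cite{RV13}, the conditional $L^8$ norms of
\[\snorm{Y_jQY_j^T-\Phi(V)},\qquad\snorm{Y_j\Pi},\qquad\snorm{QY_j^T}\]
are $O((nz)^{-1/2})$, $O(n^{-1/2})$, and $O(z^{-1/2})$, respectively.

By \eqref{eq:psi} and H\"older's inequality, we get $\snorm{\Delta_j}_2\le\Xi_j\sqrt z\snorm\psi_2$ on $\mc E(z)$, where $\mb E[1_{\mc E(z)}\Xi_j^2]\le C/(nz)$. The sum of $z\snorm\psi_2^2$ over $j$ is at most $z\snorm{\mc G}_2^2=2nm(z)$. Now \eqref{eq:test} follows from the Cauchy--Schwarz inequality.

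\textbf{Step 3: }The resolvent identity gives $\mc D_n(S_z,T_z)-\mc G=\mc D_n(S_z,T_z)\mc F$. So $\on{err}(z)$ is controlled by the values at $(S_z,T_z)$ of the functions
\[(S,T)\mapsto n^{-1}\tr\big[\mc F\,(\Theta\otimes\on{Id})\,\mc D_n(S,T)\big],\]
where $\Theta$ runs over a basis of $\mb R^{2d\times2d}$. By the Sobolev inequality, the supremum of such a function over $\{c\preceq S,T\preceq C\}$ is bounded by a constant times the $L^1$ norms of boundedly many derivatives. Each derivative, at each point, is bounded by \eqref{eq:test}.

For fixed $z$, the pair $(S_z,T_z)$ always lies in a fixed compact set, and \eqref{eq:psi} is trivial with $Z_j=z^{-1/2}$. The same proof then applies without the event $\mc E(z)$.
\end{proof}

\begin{proposition}[Local law]\label{prop:local}
Let $N_H(z)$ be the number of singular values of $H$ in $[0,z]$. For each $\epsilon>0$ there is $z_0>0$ such that
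\[\lim_{t\to\infty}\limsup_{n\to\infty}\mb P\Big[\sup_{t/n\le z\le z_0}\Big(|m(z)-\kappa_L|+\Big|\frac{N_H(z)}{nz}-\frac{2\kappa_L}\pi\Big|\Big)>\epsilon\Big]=0.\]
\end{proposition}
\begin{proof}
\textbf{Step 1: }Fix $z\le1$. By Lemma~\ref{lem:approx}, any subsequential limit in law $(S,T)$ of $(S_z,T_z)$ solves \eqref{eq:Dyson}. Let $m$ be the corresponding limit of $m(z)$. Since $\bU\preceq T^{-1}$, we have $\tr(\bU T)\le d$. By \eqref{eq:single}, $T\succeq c_0(m-dz/\delta_0^2)$. Thus $m\le\Lambda-1$ for a constant $\Lambda\ge\kappa_L+2$ which does not depend on $z$.

Suppose that $\kappa_L>0$, and let $(S_0,T_0)$ be a solution at $0$. Let $\lambda$ be least such that $T_0\preceq\lambda T$. If $S\preceq\lambda S_0$, then $\bV(S,T)\succeq\bV(S_0,T_0)/\lambda$. This would give $T\succeq z+T_0/\lambda$, contrary to the choice of $\lambda$. Hence $\snorm S\snorm T\ge\sigma_1(S_0)\sigma_1(T_0)$. It follows that $m\ge3\epsilon_0$ for all small $z$, where $0<\epsilon_0\le\min(1,\kappa_L/3)$ is a constant.

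\textbf{Step 2: }Let $\epsilon\le1$, with $\epsilon\le\epsilon_0$ if $\kappa_L>0$. There is $\gamma>0$ such that
\begin{equation}\label{eq:stability}
\mc E(z)\text{ holds and }\max(z,\on{err}(z),1/n)\le\gamma\quad\Longrightarrow\quad|m(z)-\kappa_L|\le\epsilon.
\end{equation}
Indeed, a sequence of counterexamples would subconverge to a solution of \eqref{eq:Dyson} at $z=0$ with $\tr\bU=\tr\bV\ne\kappa_L$. This contradicts Lemma~\ref{lem:unique} and the definition of $\kappa_L$.

Choose an integer $p$ with $R^{1/p}\le1+\epsilon$, and put $z_l=z_0R^{-l/p}$ for a small fixed $z_0$. Between consecutive scales, $m$ changes by a factor of at most $1+\epsilon$. By Step 1, with probability $1-o(1)$ we have $m(z_l)\le\Lambda$ for all $l<p$, and also $m(z_l)\ge2\epsilon$ if $\kappa_L>0$.

Suppose that these bounds hold at all indices before some $l\ge p$. Then either $\mc E(z_l)$ holds, or $\kappa_L=0$ and $m(z_l)<\epsilon$. By \eqref{eq:stability}, we have $|m(z_l)-\kappa_L|\le\epsilon$ outside the event $\mc E(z_l)\cap\{\on{err}(z_l)>\gamma\}$, and the induction continues. These events have total probability $O(t^{-1/2})$ over all $z_l\ge t/n$. This proves the assertion for $m$.

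\textbf{Step 3: }The measure $\mu=(nz)^{-1}\sum_k\delta_{\sigma_k(H)/z}$ satisfies $\int y(x^2+y^2)^{-1}d\mu(x)=m(yz)$. Suppose that these transforms tend to $\kappa_L$ for all $y>0$ along some sequence of measures on $[0,\infty)$. Any vague limit then has transform $\kappa_L-ay$ for some $a\ge0$, and positivity forces $a=0$. By uniqueness of Stieltjes transforms, the limit is $(2\kappa_L/\pi)\,dx$. Hence $\mu([0,1])$ is close to $2\kappa_L/\pi$ whenever $m$ is close enough to $\kappa_L$ on $[z/R',R'z]$, with $R'$ large. This proves the assertion for $N_H$.
\end{proof}

In particular, if $\kappa_L>0$, then each $t_k$ is tight, and any limit in law of $(t_k)$ satisfies
\begin{equation}\label{eq:LLN}
t_k/k\to\pi/(2\kappa_L)\qquad\text{almost surely as }k\to\infty.
\end{equation}
For $L=x_1$ and $A_1=0$ we have $\kappa_L=1$. Thus $\beta_k/k\to\pi/2$ almost surely.

We next show that $R_I$ records the smallest singular values of $H$, even on rare events.

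\begin{lemma}[Sampling]\label{lem:sampling}
Suppose that $\kappa_L>0$, and let $\delta>0$. There are $s_0$ and $c>0$ such that, for a uniformly random $I$ of size $s\ge s_0$ and all $\epsilon>0$, the numbers $\tau_k=\sqrt s\,\sigma_k(R_I)$ satisfy
\[\mb P\Big[\max_{k\le ds}|\tau_k^{-2}-t_k^{-2}|\ge\delta\epsilon^{-2}\Big]\le\delta\epsilon+e^{-cn}.\]
Here the event is understood to include the case that $H$ is singular.
\end{lemma}
\begin{proof}
\textbf{Step 1: }We claim that for each $\gamma>0$ there is $\gamma'>0$ such that, with probability $1-e^{-\Omega(n)}$,
\begin{equation}\label{eq:deloc}
\sum_{j\in J}\snorm{u_k(j)}_2^2\le\gamma\qquad\text{whenever }\sigma_k(H)\le\gamma'\text{ and }|J|\le\gamma'n.
\end{equation}
Fix a small $x>0$. Changing one block row changes $N_H(x)$ by at most $d$. So Proposition~\ref{prop:local} and the bounded differences inequality give $N_H(x)\ge\kappa_Lnx/4$ with probability $1-e^{-\Omega(n)}$. Let $\gamma'$ be much smaller than $x$. Fix $J$ and condition on $H^J$. We may assume that $\Omega_J$ holds and that there is a frame $W$ with $q=\lceil\kappa_Lnx/8\rceil$ columns such that $\snorm{H^JW}\le x$ and $B_JW=0$.

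For a fixed unit vector $\theta$, the vector $W^TY_J^T\theta$ is a linear function of the noise. This function has operator norm $O(n^{-1/2})$, and by \eqref{eq:single} its squared Hilbert--Schmidt norm is at least $c_0q/n$. By \cite[Theorem~2.1]{RV13}, we have $\snorm{W^TY_J^T\theta}_2\ge c\sqrt x$ except with probability $2e^{-cq}$. For small $\gamma'$, we may take a union bound over $J$ and over a net of vectors $\theta$, using $\snorm Y\le C$. Then
\[c\sqrt x\,\snorm{(u_k(j))_{j\in J}}_2\le\snorm{W^T(H-H^J)^Tu_k}_2\le2x.\]
This proves \eqref{eq:deloc}, since $c$ does not depend on $x$.

\textbf{Step 2: }Assume \eqref{eq:deloc} and $h<\infty$. The average of $\snorm{\zeta_j}_2^2$ is $h^2$, so $J=\{j:\snorm{\zeta_j}_2^2>h^2/\gamma'\}$ has size at most $\gamma'n$. By \eqref{eq:deloc}, $n^{-1}\sum_{j\in J}\snorm{\zeta_j}_2^2\le\gamma h^2+O(1/n)$. We bound the terms of $\Gamma_I$ with $j\in J$ by their mean, and the other terms by their variance. For large $s$, this gives
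\[\mb E_I\snorm{\Gamma_I-\mb E_I\Gamma_I}\le2\gamma h^2+O(1/n)+h^2/\sqrt{\gamma's}\le3\gamma(h^2+1).\]
By \eqref{eq:sample} and the inequalities of Weyl and Markov, the probability in the lemma is at most $\mb E\min(1,3\gamma\epsilon^2(h^2+1)/\delta)+e^{-cn}$. By \eqref{eq:HS}, this is at most $C\sqrt{\gamma/\delta}\,\epsilon+e^{-c'n}$. Take $\gamma$ small.
\end{proof}

We now come to the second stage. We use the continuous form of Holley's inequality \cite{Pre,KR}: if two probability densities on $\mb R^N$ satisfy $f(x\vee y)f'(x\wedge y)\ge f(x)f'(y)$ for all $x,y$, then $f$ stochastically dominates $f'$. The argument amounts to uniqueness of a Gibbs measure at the hard edge. For the analogous question in the bulk, see \cite{Ass}.

\begin{proposition}[Matrices with a Gaussian component]\label{prop:gaussian}
For a sequence $p\to\infty$, let $Z$ be any random $p\times p$ matrix. Put $\tau_k=\sqrt p\,\sigma_k(Z+G)$ and $\mu(t)=\sum_kt/(\tau_k^2+t^2)$.
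\begin{enumerate}
\item Suppose that $(\tau_k)$ converges in law to $(\tau_k^\infty)$, where $\tau_k^\infty/k\to\pi/(2\kappa)$ almost surely for a constant $\kappa>0$. Then $(\kappa\tau_k^\infty)$ has the law of $(\beta_k)$.
\item Suppose that $\lim_{t\to\infty}\limsup_p\mb P[\mu(t)>\epsilon]=0$ for every $\epsilon>0$. Then $\tau_1\to\infty$ in probability.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step 1: }We may multiply $Z$ on both sides by independent Haar orthogonal matrices. The density of $T=Z+G$ is then proportional to $e^{-\snorm T_2^2/2+\Psi(T)}$, where
\[\Psi(T)=\log\mb E_Z\exp\big(\sang{T,Z}-\snorm Z_2^2/2\big)\]
is smooth, convex, and orthogonally invariant on both sides. The function $\psi(x)=\Psi(\on{diag}(x)/\sqrt p)$ is convex, symmetric, and even in each coordinate. Hence the numbers $f_k=\partial_k\psi(\tau)$ satisfy
\[0\le f_1\le f_2\le\dots\le f_p.\]
With $Q=(T^TT+z^2)^{-1}$, the vector field $T\mapsto TQ$ is bounded and has divergence $z^2(\tr Q)^2-\tr(T^TTQ^2)$. Integration by parts shows that the expected divergence equals $\mb E\sang{TQ,T-\nabla\Psi(T)}$. We take $z=t/\sqrt p$ and use $\sang{TQ,T}\le p$ and $\tr(T^TTQ^2)\le\tr Q$. This gives
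\begin{equation}\label{eq:Stein}
\mb E\sum_k\frac{\tau_kf_k}{\tau_k^2+t^2}+\mb E\mu(t)^2\le1+\frac{\mb E\mu(t)}t.
\end{equation}
In particular, $\mb E\mu(t)\le2$ for $t\ge1$. Consequently,
\begin{equation}\label{eq:two}
\mb E\sum_{\tau_k\ge t}\tau_k^{-2}\le\frac4t,\qquad\mb E\Big[f_N\sum_{k\ge N}\frac{\tau_k}{\tau_k^2+1}\Big]\le3.
\end{equation}

\textbf{Step 2: }Fix $N$. Given $(\tau_l)_{l>N}$, the law $\mathsf P$ of $(\tau_1,\dots,\tau_N)$ has density proportional to
\[e^{\psi(x,\tau_{N+1},\dots,\tau_p)}\prod_{i<j\le N}(x_j^2-x_i^2)\prod_{i\le N}w_\tau(x_i),\qquad w_\tau(x)=1_{x<\tau_{N+1}}e^{-x^2/2p}\prod_{l>N}(\tau_l^2-x^2),\]
on $0\le x_1\le\dots\le x_N$. Let $\mathsf P_0$ be the same law with the factor $e^\psi$ removed.

For $\lambda>0$ and an independent Gaussian matrix $G'$, let $y_k=\lambda\sqrt p\,\sigma_k(G')$. The analogous conditional law $\mathsf Q$ has the same form as $\mathsf P_0$. Its weight $w_y$ has $e^{-x^2/(2\lambda^2p)}$ in place of $e^{-x^2/2p}$. The derivatives of $-\log w_\tau$ and $-\log w_y$ with respect to $x^2$ are
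\[E_\tau(x)=\frac1{2p}+\sum_{l>N}\frac1{\tau_l^2-x^2},\qquad E_y(x)=\frac1{2\lambda^2p}+\sum_{l>N}\frac1{y_l^2-x^2}.\]
Each factor $(x_j^2-x_i^2)_+$ is log-supermodular, and $e^\psi$ is increasing. So Holley's inequality gives the following.
\begin{itemize}
\item[(i)] If $y_{N+1}\le\tau_{N+1}$ and $E_\tau\le E_y$ on $[0,y_{N+1})$, then $\mathsf P$ dominates $\mathsf Q$.
\item[(ii)] If $\tau_{N+1}\le y_{N+1}$ and $E_y\le E_\tau$ on $[0,\tau_{N+1})$, then $\mathsf Q$ dominates $\mathsf P_0$.
\end{itemize}

\textbf{Step 3: }Assume the hypothesis of (1). Since the harmonic series diverges, the second bound in \eqref{eq:two} shows that $f_N\to0$ in probability. By convexity,
\[0\le D:=\psi(\tau)-\psi(0,\dots,0,\tau_{N+1},\dots,\tau_p)\le N\tau_Nf_N.\]
Thus $D\to0$ in probability. As $d\mathsf P_0/d\mathsf P\ge e^{-D}$, the expected total variation distance between $\mathsf P$ and $\mathsf P_0$ tends to $0$.

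Let $\lambda<1/\kappa$, choose $1<\theta<1/(\kappa\lambda)$, and let $\epsilon>0$. For large $N$, we have $\tau_l^\infty>\theta\lambda\beta_l$ for all $l>N$ with probability at least $1-\epsilon$. So for any fixed $N'$ and large $p$, we have $\tau_l>\theta y_l$ for $N<l\le N'$ with probability at least $1-2\epsilon$. On this event, for $x<y_{N+1}$,
\[E_y(x)-E_\tau(x)\ge\frac{1-\theta^{-2}}{y_{N+1}^2}-\frac1{2p}-\sum_{l>N'}\frac1{\tau_l^2-y_{N+1}^2}.\]
By the first bound in \eqref{eq:two}, the right side is positive except with probability $\epsilon$, if $N'$ and then $p$ are large. So (i) applies with probability at least $1-3\epsilon$. It follows that $\mb E\phi(\tau^\infty)\ge\mb E\phi(\lambda\beta)$ for every bounded, continuous, increasing function $\phi$ of finitely many coordinates.

For $\lambda>1/\kappa$, the same argument with (ii) gives the reverse inequality. Here we apply \eqref{eq:two} to $G'$ and use that $\mathsf P$ is close to $\mathsf P_0$. Letting $\lambda\to1/\kappa$ proves (1).

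\textbf{Step 4: }Assume the hypothesis of (2). Fix any $\lambda>0$ and put $t=4\lambda N$. If $N$ and then $p$ are large, then with probability close to $1$,
\[y_{N+1}\le t/2,\qquad y_{2N}\le t,\qquad\mu(t)\le1/(16\lambda).\]
At most $2t\mu(t)\le N/2$ of the $\tau_l$ are then below $t$, so $\tau_{N+1}\ge t$. On $[0,y_{N+1})$, we have
\[E_\tau\le\frac1{2p}+\frac{8\mu(t)}{3t}\le\frac1{4\lambda t}=\frac N{t^2}\le E_y.\]
By (i), $\tau_1$ asymptotically dominates $\lambda\beta_1$. Since $\lambda$ is arbitrary, (2) follows.
\end{proof}

For the third stage, we need an elementary fact in fixed dimension.

\begin{lemma}[Linearity at the origin]\label{lem:origin}
Fix $p$. Uniformly over $Z\in\mb R^{p\times p}$, as $\epsilon,\epsilon'\downarrow0$,
\[\epsilon^{-1}\mb P[\sigma_1(Z+G)\le\epsilon]-\epsilon'^{-1}\mb P[\sigma_1(Z+G)\le\epsilon']\to0.\]
\end{lemma}
\begin{proof}
If $\sigma_1(Z)\ge\Lambda+1$, the events force $\snorm G_2\ge\Lambda$. On that region, the density of $G$ is at most $C_pe^{-\Lambda^2/4}$ times that of $\sqrt2G$. By \eqref{eq:SST}, both terms are then $O(e^{-\Lambda^2/4})$. So, after a rotation, we may assume that the last row of $Z$ is bounded.

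Let $T'$ consist of the first $p-1$ rows of $T=Z+G$, and let $T'^+$ be its pseudoinverse. Each row of $T'$ is within $x$ of the span of the other $p-2$ rows with probability $O(x^2)$. Thus $\mb P[\snorm{T'^+}\ge x]=O(x^{-2})$. Write the last row of $T$ as $yv^T+r$, where $v$ is a unit normal to the row space of $T'$ and $r$ lies in that row space. Given $T'$ and $r$, the variable $y$ is Gaussian with variance $1$. We have
\[T^{-1}=(T'^+,0)+y^{-1}v\,(-rT'^+,1).\]
So, except with probability $O(\epsilon^{4/3})$, the norm $\snorm{T^{-1}}$ is within $\epsilon^{-2/3}$ of $\chi/|y|$, where $\chi=\snorm{(-rT'^+,1)}_2$. Moreover, $\mb E\chi^{3/2}=O(1)$. If $f$ is the conditional density of $y$, then $\int_{-x}^xf=2xf(0)+O(x^{3/2})$ for all $x\ge0$. Hence $\mb P[\sigma_1(T)\le\epsilon]=2\epsilon\,\mb E[\chi f(0)]+O(\epsilon^{4/3})$.
\end{proof}

\begin{proposition}[Stable pencils]\label{prop:pencil}
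For every $\delta>0$ there is $c>0$ such that, for all $\epsilon\ge0$,
\[|\mb P[t_1\le\epsilon]-F(\kappa_L\epsilon)|\le\delta\epsilon+e^{-cn}.\]
If $\kappa_L>0$, then $(\kappa_Lt_k)\to(\beta_k)$ in finite-dimensional distributions.
\end{proposition}
\begin{proof}
Let $I$ be a uniformly random $s$-subset, and let $\tau_k=\sqrt s\,\sigma_k(R_I)$.

\textbf{Step 1: }Let $s=s(n)\to\infty$ so slowly that Lemma~\ref{lem:LLT}(1) still holds and $se^{-c_sn}\to0$. Then $(\tau_k)$ has the same limits in law as the sequence in Proposition~\ref{prop:gaussian} for $Z/\alpha+G$ and $p=ds$, up to the fixed factor $\alpha/\sqrt d$. That proposition is unaffected by such a factor.

Suppose that $\kappa_L>0$. By Lemma~\ref{lem:sampling}, $(\tau_k)$ and $(t_k)$ have the same subsequential limits. By \eqref{eq:LLN} and Proposition~\ref{prop:gaussian}(1), every such limit has the law of $(\beta_k/\kappa_L)$.

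Suppose that $\kappa_L=0$. The function $y\mapsto ty/(1+t^2y)$ is concave, so \eqref{eq:sample} and Jensen's inequality for traces give
\[\mb E_I\sum_k\frac t{\tau_k^2+t^2}\le m(t/n).\]
By Proposition~\ref{prop:local} and Proposition~\ref{prop:gaussian}(2), $\tau_1\to\infty$ in probability. By \eqref{eq:single} for $H^T$, at least $\delta_0n$ blocks of $u_1$ have norm at least $c/\sqrt n$, unless $\sigma_1(H)>\delta_0$. In the former case, $\tau_1^{-2}\ge(\Gamma_I)_{11}\ge ct_1^{-2}$ with probability $1-o(1)$. Hence $t_1\to\infty$ in probability. Since $h^2\le2m(t/n)/t$ when $t_1\ge t$, we also have $h\to0$ in probability.

In both cases, $\mb P[t_1\le\epsilon]\to F(\kappa_L\epsilon)$ uniformly on bounded intervals. The desired bound is trivial for $\epsilon\ge1/\delta$. So it remains to treat $\epsilon\le\epsilon_0$, for some $\epsilon_0>0$ of our choice.

\textbf{Step 2: }Now fix $s$. By Lemma~\ref{lem:LLT}(2) and Lemma~\ref{lem:origin}, there are $\epsilon_0\in(0,\delta)$ and numbers $a_n\ge0$ such that
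\begin{equation}\label{eq:slope}
|\mb P[\tau_1\le\epsilon]-a_n\epsilon|\le\delta\epsilon+e^{-cn}\qquad\text{for }0\le\epsilon\le2\epsilon_0.
\end{equation}
If $\kappa_L>0$, take $s=s_0$ from Lemma~\ref{lem:sampling}. Comparing $\{t_1\le\epsilon\}$ with the events $\{\tau_1\le\epsilon(1\pm\delta)^{-1/2}\}$ gives
\[\mb P[t_1\le\epsilon]=(1+O(\delta))a_n\epsilon+O(\delta\epsilon+e^{-cn})\qquad\text{for }\epsilon\le\epsilon_0.\]
Step 1, applied at $\epsilon=\epsilon_0$, shows that $a_n=\kappa_L+O(\delta)$. Since $F(x)=x+O(x^2)$, the bound follows with $O(\delta)$ in place of $\delta$.

If $\kappa_L=0$, take $s=1$. By \eqref{eq:sample}, $\mb P[\tau_1\le\epsilon_0]\le\mb E\min(1,\epsilon_0^2h^2)\to0$, so $a_n=O(\delta)$. The first inequality in \eqref{eq:HS} and \eqref{eq:slope} now give $\mb P[t_1\le\epsilon]=O(\delta\epsilon+e^{-cn})$ for $\epsilon\le\epsilon_0/C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
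Let $L$ be the pencil from Lemma~\ref{lem:linear}. Set
\begin{equation}\label{eq:kappaP}
\kappa_P=\sqrt{\bU_{11}\bV_{11}}
\end{equation}
at the solution of \eqref{eq:Dyson} with $z=0$, and set $\kappa_P=0$ if there is none.

For $0<\theta\le1$, let $\Theta=\on{diag}(1,\theta,\dots,\theta)$. The pencil $L_\theta=\Theta^{-1}L\Theta^{-1}$ is stable. Its solutions at $z=0$ correspond to those of $L$, with $(\bU,\bV)$ replaced by $(\Theta\bU\Theta,\Theta\bV\Theta)$. Hence $\kappa_{L_\theta}\to\kappa_P$ as $\theta\to0$.

Let $H_\theta=L_\theta(X)$. The matrix $P(X)^{-1}$ is a corner of $H_\theta^{-1}=\Theta H^{-1}\Theta$. The rest of $H_\theta^{-1}$ is a sum of two matrices, each of the form $\theta\,\Pi H^{-1}\Pi'$ with $\snorm\Pi,\snorm{\Pi'}\le1$. Weyl's inequalities therefore give, for $0<\delta<1$,
\begin{gather}
0\le\sigma_k(H_\theta)^{-1}-\sigma_k(P(X))^{-1}\le2\theta\,\sigma_1(H)^{-1},\label{eq:transfer1}\\
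N_{P(X)}(x)\le N_{H_\theta}(x)\le N_{P(X)}\big(x/(1-\delta)\big)+2N_H(2\theta x/\delta).\label{eq:transfer2}
\end{gather}
Apply Proposition~\ref{prop:local} to \eqref{eq:transfer2}, and let $n\to\infty$, $x\to0$, $\theta\to0$, and $\delta\to0$, in this order. We obtain $\nu([0,x])/x\to2\kappa_P/\pi$. Thus $\kappa$ exists and equals $\kappa_P$, whichever subsequence was chosen.

By \eqref{eq:transfer1},
\[\mb P\Big[n\sigma_1(H_\theta)\le\frac\epsilon{1+\delta}\Big]-\mb P\Big[t_1\le\frac{2\theta\epsilon}\delta\Big]\le\mb P[n\sigma_1(P(X))\le\epsilon]\le\mb P[n\sigma_1(H_\theta)\le\epsilon].\]
Choose $\theta\le\delta^2$ with $|\kappa_{L_\theta}-\kappa|\le\delta$. Since $F$ is Lipschitz, Proposition~\ref{prop:pencil} for $L_\theta$ and \eqref{eq:HS} for $L$ give \eqref{eq:main} with $O(\delta)$ in place of $\delta$. The joint convergence follows from \eqref{eq:transfer1} in the same way, because $1/t_1$ is tight.
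\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:commutator}]
The coefficient matrix of $P=x_1x_2-x_2x_1$ has rank $2$. So $P$ is irreducible, and it has no linearization of size at most $2$. The pencil
\[L=\begin{pmatrix}0&x_1&x_2\\-x_2&1&0\\x_1&0&1\end{pmatrix}\]
is therefore minimal in the sense of Lemma~\ref{lem:linear}. With $A_1=A_2=0$, the pair $S=T=\on{Id}$ gives $\bU=\bV=\on{diag}(1,1/2,1/2)$ and solves \eqref{eq:Dyson} at $z=0$. Hence $\kappa=1$ along every subsequence. Since $nP(X)=M_1M_2-M_2M_1$, the claim follows from \eqref{eq:main} for bounded $\epsilon$, and then by monotonicity for all $\epsilon$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AEKN} J.~Alt, L.~Erd\H os, T.~Kr\"uger, and Yu.~Nemish, \emph{Location of the spectrum of Kronecker random matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{55} (2019).
\bibitem{Ass} T.~Assiotis, \emph{Uniqueness for DLR equations of $\mathsf{Sine}_\beta$}, arXiv:2609.06832.
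\bibitem{Bulk} \emph{Bulk universality for polynomials of Wigner matrices}, arXiv:2612.10014.
\bibitem{CL} Z.~Che and P.~Lopatto, \emph{Universality of the least singular value for the sum of random matrices}, arXiv:1908.04060.
\bibitem{CES} G.~Cipolloni, L.~Erd\H os, and D.~Schr\"oder, \emph{Optimal lower bound on the least singular value of the shifted Ginibre ensemble}, Probab. Math. Phys. \textbf{1} (2020).
\bibitem{Cohn} P.~M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.
\bibitem{CKMYZ} B.~Collins, Y.~Kitagawa, A.~Miyagawa, W.~Yuan, and P.~Zhong, \emph{Brown measures and spectral convergence for arbitrary GUE polynomials}, arXiv:2611.12785.
\bibitem{CGH} N.~Cook, A.~Guionnet, and J.~Husson, \emph{Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{58} (2022).
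\bibitem{Ede} A.~Edelman, \emph{Eigenvalues and condition numbers of random matrices}, SIAM J. Matrix Anal. Appl. \textbf{9} (1988).
\bibitem{Gong} S.~Gong, \emph{The Spielman--Teng bound with the optimal exponential rate}, arXiv:2612.05941.
\bibitem{Han1} Y.~Han, \emph{Brown measure convergence for the spectrum of polynomials in Ginibre matrices}, arXiv:2606.01664.
\bibitem{Han2} Y.~Han, \emph{Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints}, arXiv:2611.20657.
\bibitem{HC} H.~He and G.~Cheng, \emph{The smallest singular value of a random sign matrix: the Spielman--Teng conjecture}, arXiv:2611.32090.
\bibitem{HKV} J.~W. Helton, I.~Klep, and J.~Vol\v ci\v c, \emph{Factorization of noncommutative polynomials and Nullstellens\"atze for the free algebra}, Int. Math. Res. Not. (2022).
\bibitem{HRS} J.~W. Helton, R.~Rashidi Far, and R.~Speicher, \emph{Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints}, Int. Math. Res. Not. (2007).
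\bibitem{Hig} G.~Higman, \emph{The units of group-rings}, Proc. London Math. Soc. \textbf{46} (1940).
\bibitem{JSS} V.~Jain, A.~Sah, and M.~Sawhney, \emph{On the smoothed analysis of the smallest singular value with discrete noise}, Bull. Lond. Math. Soc. \textbf{54} (2022).
\bibitem{KR} S.~Karlin and Y.~Rinott, \emph{Classes of orderings of measures and related correlation inequalities. I}, J. Multivariate Anal. \textbf{10} (1980).
\bibitem{King} A.~D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. \textbf{45} (1994).
\bibitem{Pre} C.~J. Preston, \emph{A generalization of the FKG inequalities}, Comm. Math. Phys. \textbf{36} (1974).
\bibitem{RR} J.~Ram\'irez and B.~Rider, \emph{Diffusion at the random matrix hard edge}, Comm. Math. Phys. \textbf{288} (2009).
\bibitem{RV08} M.~Rudelson and R.~Vershynin, \emph{The Littlewood--Offord problem and invertibility of random matrices}, Adv. Math. \textbf{218} (2008).
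\bibitem{RV09} M.~Rudelson and R.~Vershynin, \emph{Smallest singular value of a random rectangular matrix}, Comm. Pure Appl. Math. \textbf{62} (2009).
\bibitem{RV13} M.~Rudelson and R.~Vershynin, \emph{Hanson--Wright inequality and sub-Gaussian concentration}, Electron. Commun. Probab. \textbf{18} (2013).
\bibitem{SSS} A.~Sah, J.~Sahasrabudhe, and M.~Sawhney, \emph{On the Spielman--Teng conjecture}, Geom. Funct. Anal. \textbf{35} (2025).
\bibitem{SST} A.~Sankar, D.~A. Spielman, and S.-H. Teng, \emph{Smoothed analysis of the condition numbers and growth factors of matrices}, SIAM J. Matrix Anal. Appl. \textbf{28} (2006).
\bibitem{ST} D.~A. Spielman and S.-H. Teng, \emph{Smoothed analysis of algorithms: why the simplex algorithm usually takes polynomial time}, J. ACM \textbf{51} (2004).
\bibitem{TV} T.~Tao and V.~Vu, \emph{Random matrices: the distribution of the smallest singular values}, Geom. Funct. Anal. \textbf{20} (2010).
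\bibitem{TVs} T.~Tao and V.~Vu, \emph{Smooth analysis of the condition number and the least singular value}, Math. Comp. \textbf{79} (2010).
\bibitem{Vol} J.~Vol\v ci\v c, \emph{Free Bertini's theorem and applications}, Proc. Amer. Math. Soc. \textbf{148} (2020).
\end{thebibliography}

\end{document}
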